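# Alternating quotients and strong approximation for mapping class groups of fixed genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the mapping class group of every closed surface of genus $g\ge3$ is residually alternating, and that every closed surface group of genus $g\ge2$ has infinitely many characteristic alternating quotients. We also prove that the Dunfield–Thurston classification of finite covers holds for all subgroups of $\mathrm{GL}_n(\mathbb F_p)$ above a genus independent of $p$.

## 1. Introduction

Let $\Sigma_g$ be the closed oriented surface of genus $g$, with fundamental group $\pi_g$ and mapping class group $\mathrm{Mod}_g$. For a surface $\Sigma$ and a nonabelian finite simple group $Q$, put
$$X(\Sigma,Q)=\mathrm{Epi}(\pi_1\Sigma,Q)/\mathrm{Aut}(Q).$$

Gilman [Gi] proved that, for $n\ge3$ and all primes $p\ge5$, the group $\mathrm{Out}(F_n)$ permutes the $\mathrm{PSL}_2(\mathbb F_p)$-quotients of $F_n$ transitively, as an alternating or symmetric group. We study the corresponding problem for a surface of **fixed** genus; see [Lu, §10] for the analogy.

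### Previous results

* Dunfield and Thurston [DT, Theorem 1.3] proved that, if $g$ is large **depending on $Q$**, the orbits on $X(\Sigma_g,Q)$ correspond to $H_2(Q;\mathbb Z)/\mathrm{Out}(Q)$, and the action on each is alternating. Their proof is ineffective, and its first step needs $g>|Q|$. That step was improved for groups with large abelian normal subgroups in [CDM, Theorem 7.2]. These results cover no infinite family of simple groups in any one genus.
* In fixed genus, the known infinite families of simple quotients of $\mathrm{Mod}_g$ are of Lie type [Fu, MR, DGS]. The same holds for characteristic simple quotients of $\pi_g$ [FL]. See [DGS, §1.1] for a recent account. Arbitrarily large symmetric quotients were known for finite-index subgroups [MR, BL].
* For the once-punctured torus, transitivity on Markoff triples modulo large primes is due to Bourgain–Gamburd–Sarnak [BGS] and Chen [Ch]. Alternating or symmetric actions were obtained by Meiri–Puder [MP]. Hanany [Ha] constructed characteristic alternating quotients of $F_2$.

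### New results

**Theorem A.** Let $g\ge2$, and let $p$ range over the primes $\ge5$.

1. If $g\ge3$, the epimorphisms that factor through a free group form one orbit in $X(\Sigma_g,\mathrm{PSL}_2(\mathbb F_p))$. The group $\mathrm{Mod}_g$ acts on it as the full alternating group.
2. There are homomorphisms
$$\alpha_p:\mathrm{Mod}_g\to \mathrm{Sym}(n_p),\qquad \beta_p:\mathrm{Aut}(\pi_g)\to\mathrm{Sym}(m_p),\qquad n_p,m_p\ge p,$$
whose images contain the alternating group. Every noncentral element of either source has nontrivial image for all but finitely many $p$. For all large $p$, $\beta_p(\mathrm{Inn}\,\pi_g)=\mathrm{Alt}(m_p)$.

A group is *fully residually alternating* if every finite subset injects into some finite alternating quotient.

**Corollary B.** For $g\ge2$, the group $\pi_g$ has infinitely many characteristic subgroups with alternating quotient, and their intersection is trivial. For $g\ge3$, the following groups are fully residually alternating:

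* $\mathrm{Mod}_g$;
* every group between $\mathrm{Inn}(\pi_g)$ and $\mathrm{Aut}^+(\pi_g)$;
* the fundamental group of every closed orientable hyperbolic 3-manifold that fibres over the circle with fibre $\Sigma_g$.

Dunfield and Thurston [DT, §1] ask whether hyperbolic 3-manifold groups should have many alternating quotients. Corollary B answers this for the fibred manifolds above.

A *section* of a group is a quotient of a subgroup.

**Theorem C.** For every $n$ there is $g_0(n)$ such that the following hold for every $g\ge g_0(n)$, **every prime $p$**, and every section $G$ of $\mathrm{GL}_n(\mathbb F_p)$.

1. The invariant $\rho\mapsto\rho_*[\Sigma_g]$ is a bijection from the set of $\mathrm{Mod}_g$-orbits on $\mathrm{Epi}(\pi_g,G)/\mathrm{Inn}(G)$ to $H_2(G;\mathbb Z)$.
2. If $G$ is nonabelian simple, $\mathrm{Mod}_g$ acts on each orbit in $X(\Sigma_g,G)$ as the full alternating group, of degree at least six.

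In particular, for $g\ge g_0(n)$ and all $p\ge5$, the action on conjugacy classes of epimorphisms $\pi_g\to\mathrm{SL}_n(\mathbb F_p)$ is transitive. This is strong approximation modulo primes in the sense of [BGS], in large genus. For a related theorem on free groups, see [AG].

Some dependence on $n$ is necessary, because [FL] gives fixed points in $X(\Sigma_g,Q)$ in every genus $g\ge2$. We do not determine the least $g_0(n)$. For groups over $\mathbb F_{p^e}$, our bound depends on $e$ as well as the Lie rank.

### Method

Theorem A rests on Hanany's idea for $B_4$ [Ha, §§5–6], which builds on [MP]. One chooses a point at which every generator has unipotent monodromy, uses coprimality of element orders to control blocks, and applies a theorem of Guralnick–Magaard. The alternating quotient then passes to the normal subgroup of inner automorphisms. Our additional observation is that a proper block determines traces (Lemma 2.2(iii)). This makes the method work in every genus.

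Theorem C combines the same link between Dehn twists and element orders with growth in finite simple groups.

## 2. A criterion for alternating actions

In §§2–3, $Q=\mathrm{PSL}_2(\mathbb F_p)$ with $p\ge5$, so $\mathrm{Aut}(Q)=\mathrm{PGL}_2(\mathbb F_p)$. Every element of $Q$ has order $p$ or order prime to $p$. Call those of order $p$ *unipotent*. Each has a unique lift $1+N$ with $N\ne0$ nilpotent, and
$$\mathrm{tr}\big((1+N)^k(1+N')\big)=2+k\,\mathrm{tr}(NN').\tag{1}$$
Two unipotents commute exactly when $\mathrm{tr}(NN')=0$, and then each is a power of the other. Otherwise they generate $Q$.

A *curve* is a simple closed curve, and $T_c$ is the Dehn twist about $c$. We use two standard facts.

**(T1)** If $\rho(c)^k=1$, then $T_c^k$ fixes $\rho$.

**(T2)** Suppose that $a,b$ cross once, and base them at the crossing. The images of $b$ under powers of $T_a$ are the curves $a^kb$, $k\in\mathbb Z$. Each crosses $a$ once. The twists about any two consecutive ones generate $\langle T_a,T_b\rangle$.

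**Theorem 2.1.** Let $\Sigma$ be an oriented surface. Suppose that $\pi_1\Sigma$ is generated by simple loops $x_1,\dots,x_\ell$, any two of which meet only at the base point and cross there. Let $\mathcal C$ consist of the $x_i$ and finitely many further curves, each crossing some $x_i$ once. Put $\Gamma=\langle T_c:c\in\mathcal C\rangle$.

Let $\rho\in X(\Sigma,Q)$ send every curve of $\mathcal C$ to a unipotent. Write $\rho(x_i)=1+N_i$ and $O=\Gamma\rho$. Then there is a block $B\ni\rho$ of $O$ with the following properties.

* The set $\bar O$ of translates of $B$ has at least $p$ elements, and $\Gamma$ acts on it as $\mathrm{Alt}(\bar O)$ or $\mathrm{Sym}(\bar O)$.
* The only possible member of $B$ other than $\rho$ is $\rho^-:x_i\mapsto\rho(x_i)^{-1}$.
* If the $N_i$ span a plane, then $B=\{\rho\}$, so $\bar O=O$.

**Lemma 2.2.** Let $B\subset O$ be a block with stabilizer $H\le\Gamma$. Let $a,b,c$ be curves whose twists lie in $\Gamma$, with $a,b$ crossing once.

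(i) If $\sigma(c)$ and $\sigma'(c)$ have coprime orders for some $\sigma,\sigma'\in B$, then $T_c\in H$.

(ii) If some $\sigma\in B$ sends $a,b$ to unipotents and $T_a\in H$, then $T_b\in H$.

(iii) Suppose that $T_a\notin H$ and that every $\sigma\in B$ sends $a,b$ to unipotents $1+N_\sigma$, $1+N'_\sigma$. Then $\lambda(\sigma)=\mathrm{tr}(N_\sigma N'_\sigma)$ is constant on $B$.

*Proof.* (i) By (T1), $H$ contains two powers of $T_c$ with coprime exponents.

(ii) The points $T_a^k\sigma$ lie in $B$. By (T2), their values on $b$ run through conjugates of all the elements $\sigma(a)^k\sigma(b)$. If $\sigma(a)$ and $\sigma(b)$ commute, one of these is trivial. Otherwise, by (1), one has trace different from $\pm2$. In either case (i) applies.

(iii) Suppose that $\lambda=\lambda(\sigma)$ and $\lambda'=\lambda(\sigma')$ differ. We may assume $\lambda\neq0$.

If $\lambda'\ne0$, take $k\equiv-4/\lambda$ and $c=a^kb$. Then $\sigma(c)$ is nontrivial of trace $-2$, hence unipotent. But $\sigma'(c)$ has trace $2+k\lambda'\ne\pm2$. So $T_c\in H$ by (i), and then $T_a\in H$ by (ii), a contradiction.

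If $\lambda'=0$, every $\sigma'(a^kb)$ has order $1$ or $p$. On the other hand, $\sigma(a^kb)$ has order prime to $p$ unless $k\equiv0$ or $k\equiv-4/\lambda$. Since $p\ge5$, two consecutive integers avoid these residues. By (i) and (T2), we again get $T_a\in H$. ∎

We use the following consequence of [GM, Theorem 1]; see also [MP, Theorem 4.13].

**Guralnick–Magaard.** Suppose that a primitive group $G\le\mathrm{Sym}(\Omega)$ contains an element of odd prime order fixing at least half the points. Then $\Omega=\Delta^r$, where $\Delta$ is the set of $k$-subsets of an $m$-set, $m\ge5$ and $1\le k\le m/2$. Moreover $A_m^r\le G\le S_m\wr S_r$ in the product action.

*Proof of Theorem 2.1.* The computation in Lemma 2.2(ii) shows that $|O|>1$. Choose a maximal proper block $B\ni\rho$, possibly a singleton, with stabilizer $H$. Then $\Gamma$ is primitive on $\bar O$.

**Step 1: the block.** If one $T_c$ with $c\in\mathcal C$ lay in $H$, then all would by Lemma 2.2(ii), giving $B=O$. So none does. By (i), every $\sigma\in B$ sends each $x_i$ to a unipotent $1+N_i'$. By (iii),
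$$\mathrm{tr}(N_iN_j)=\mathrm{tr}(N_i'N_j')\qquad\text{for all }i,j.$$

Consider the three-dimensional quadratic space $\mathfrak{sl}_2(\mathbb F_p)$. Since $Q$ is nonabelian, each of the two families contains two nonorthogonal null vectors. Each therefore spans a hyperbolic plane or the whole space. These spans are nondegenerate, so $N_i\mapsto N_i'$ defines an isometry between them. By Witt's theorem it extends to an element of
$$\mathrm O(\mathfrak{sl}_2)=\{\pm1\}\times\mathrm{Ad}\,\mathrm{PGL}_2(\mathbb F_p).$$
Hence $\sigma=\rho$ or $\sigma=\rho^-$. If the span is a plane, the extension can be chosen with determinant one, and then $\sigma=\rho$.

**Step 2: cycles.** Let $c\in\mathcal C$. By (T1), every cycle of $T_c$ on $\bar O$ has length $p$ or length prime to $p$. Since $T_c\notin H$, the point $B$ lies in a $p$-cycle. In particular $|\bar O|\ge p$.

There is also a 3-cycle. Choose $a,b$ among the $x_i$ with noncommuting images. By (1), for some curve $e=a^kb$ the element $\rho(e)$ has a lift $E$ of trace $1$, so it has order $3$. Let $U$ be the lift of $\rho(a)$ with trace $2$. If $T_e\in H$, then Step 1 applied to $T_e^{\pm1}\rho$ shows that $UE$ and $UE^{-1}$ both have trace $\pm2$. This is impossible, since
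$$\mathrm{tr}(UE)+\mathrm{tr}(UE^{-1})=\mathrm{tr}(U)\,\mathrm{tr}(E)=2\notin\{0,4,-4\}.$$
Thus $B$ lies in a 3-cycle of $T_e$. By the braid relation, $T_e$ and all the $T_c$ are conjugate in $\Gamma$.

It follows that the permutation $T_c$ of $\bar O$ has powers $s_c,t_c$ of orders $p,3$ with disjoint supports. The support of $s_c$ is the union of the $p$-cycles of $T_c$.

If $a,b\in\mathcal C$ cross once, then $s_a$ and $s_b$ do not commute. Indeed, some $T_b^k\rho$ sends $a$ to a non-unipotent, so its block lies outside the support of $s_a$. That block lies in the $s_b$-orbit of $B$, whereas $B$ lies in the support of $s_a$.

**Step 3: the group.** One of $s_c,t_c$ fixes at least half of $\bar O$. So $\bar O=\Delta^r$ as in the Guralnick–Magaard theorem.

Suppose that $r\ge2$. An element outside $S_m^r$ fixes a proportion at most $1/|\Delta|$ of the points, while every nontrivial element moves a proportion at least $2/|\Delta|$. Hence $s_c,t_c\in S_m^r$. Elements acting nontrivially in different coordinates have overlapping supports. So $s_c$ acts nontrivially in exactly one coordinate, say $i(c)$.

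By the noncommutation above, $i(c)$ is independent of $c\in\mathcal C$. Each $T_c$ centralizes $s_c$, so it preserves this coordinate. The fibres of the projection to that coordinate are then nontrivial blocks, a contradiction. Thus $r=1$.

Suppose that $k\ge2$. View $s_c,t_c$ in $S_m$, and choose $y,z$ with $s_cy\ne y$ and $t_cz\ne z$. As $2\le k\le m-2$, some $k$-set contains exactly one point of each pair $\{y,s_cy\}$ and $\{z,t_cz\}$. Both permutations move this set, a contradiction. Hence $k=1$. ∎

## 3. Proofs of Theorem A and Corollary B

Form $\Sigma_g$ by identifying opposite sides of a regular $4g$-gon. Removing the vertex gives a once-punctured surface $\Sigma_g^*$. Number the sides consecutively and use the centre as base point. For $1\le i\le2g$, let $x_i$ be the straight loop that leaves through the midpoint of side $i$ and returns through the opposite side.

These loops cross pairwise once. They freely generate $\pi_1\Sigma_g^*$, and in $\pi_g$ they satisfy the single relation
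$$(x_1x_2^{-1}x_3\cdots x_{2g}^{-1})(x_1^{-1}x_2x_3^{-1}\cdots x_{2g})=1.$$

For $1\le j\le2g-2$, the curve $y_j=x_jx_{j+1}^{-1}x_{j+2}$ is one of the two boundary components of a neighbourhood of $x_j\cup x_{j+1}\cup x_{j+2}$. It crosses each other $x_i$ once. Put $\mathcal C_j=\{x_1,\dots,x_{2g},y_j\}$.

*The twists about $\mathcal C_j$ generate the mapping class group of either surface.* By rotation we may take $j=1$. The curve $d_i=x_ix_{i+1}^{-1}$ consists of the segment joining the midpoints of sides $i,i+1$ and the opposite segment. Its twist lies in $\langle T_{x_i},T_{x_{i+1}}\rangle$. The curves $x_1,d_1,\dots,d_{2g-1}$ form a chain, and $y_1$ is a boundary component of a neighbourhood of the first three. These are the Humphries curves, whose twists generate [FM, §4.4].

We recall that $\mathrm{Mod}(\Sigma_g^*)=\mathrm{Aut}^+(\pi_g)$, and that allowing orientation reversal gives $\mathrm{Aut}(\pi_g)$. For $g\ge3$, both $\mathrm{Mod}_g$ and $\mathrm{Mod}(\Sigma_g^*)$ are perfect [FM, Chapters 5 and 8].

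Put
$$u=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad v=\begin{pmatrix}1&0\\2&1\end{pmatrix},\qquad w_i=v^iuv^{-i}.$$
The elements $u,v$ freely generate a subgroup of $\mathrm{PSL}_2(\mathbb Z)$, and hence so do the $w_i$. Modulo $p$, the pairs $u,v$ and $w_i,w_{i+1}$ are noncommuting unipotents, so they generate $Q$.

**Part 1.** Send $x_1,x_2$ to $u$ and all other $x_i$ to $v$, modulo $p$. This epimorphism factors through a free group, and its $N_i$ span a plane. By Theorem 2.1 for $\mathcal C_1$ and perfectness, $\mathrm{Mod}_g$ acts on its orbit as the alternating group.

Every homomorphism from $\pi_g$ to a free group extends over a handlebody bounded by $\Sigma_g$. All such handlebodies are equivalent under $\mathrm{Mod}_g$, and the stabilizer of one maps onto $\mathrm{Out}(F_g)$. Gilman's transitivity theorem therefore identifies the orbit as claimed.

**Part 2.** Define representations into $\mathrm{PSL}_2(\mathbb Z)$ as follows.

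* On $\Sigma_g$, set $\rho(x_{2i-1})=\rho(x_{2i})=w_i$, and use $\mathcal C_1$.
* On $\Sigma_g^*$, send $(x_1,\dots,x_{2g})$ to $(w_{1-g},\dots,w_{-1},w_0,w_0,w_1,\dots,w_{g-1})$, and use $\mathcal C_g$.

The reductions $\rho_p$ satisfy the hypotheses of Theorem 2.1. The actions on the resulting sets $\bar O_p$ define $\alpha_p$, and define $\beta_p$ on $\mathrm{Aut}^+(\pi_g)$.

In the punctured case, a reflection of the polygon sends $x_i$ to $x_{2g+1-i}^{-1}$. Conjugation by $\mathrm{diag}(1,-1)$ sends $w_i$ to $w_{-i}^{-1}$. The reflection therefore fixes both $\rho_p$ and $\rho_p^-$ in $X(\Sigma_g^*,Q)$. Since it normalizes $\mathrm{Mod}(\Sigma_g^*)$, it acts on $\bar O_p$. This extends $\beta_p$ to $\mathrm{Aut}(\pi_g)$.

In either case let $K=\ker\rho$. We also have $K=\ker\rho^-$, because inverting all the $w_i$ is an automorphism of the free group they generate. Suppose that an orientation-preserving class $\varphi$ acts trivially on $\bar O_p$ for infinitely many $p$. For those $p$, the group $\varphi(\ker\rho_p)$ is $\ker\rho_p$ or $\ker\rho_p^-$. Intersecting over infinitely many primes with the same alternative gives $\varphi(K)=K$. The same holds for all conjugates of $\varphi$. We show that $\varphi$ is central.

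*Closed case.* Here $K$ is normally generated by the cut system $d_1,d_3,\dots,d_{2g-1}$. So the normal closure of $\varphi$ preserves the set of meridians of a handlebody. If $\varphi$ is noncentral, this normal closure contains a pseudo-Anosov class [Lo]. The attracting laminations of its conjugates are limits of meridians. They are dense in $\mathcal{PML}$, since $\mathrm{Mod}_g$ acts minimally there [FLP]. But the meridians are nowhere dense in $\mathcal{PML}$ [Ma], a contradiction.

*Punctured case.* Here $K$ is the normal closure of $d_g$ in a free group. By Magnus's theorem, elements of a free group with the same normal closure are conjugate up to inversion. Thus all conjugates of $\varphi$ fix the nonseparating curve $d_g$, and so $\varphi$ fixes every nonseparating curve. It commutes with the generating twists, so it is central.

The centralizer of $\mathrm{Inn}(\pi_g)$ in $\mathrm{Aut}(\pi_g)$ is trivial, so in the punctured case $\varphi=1$. An orientation-reversing class has a nontrivial commutator with some inner automorphism, so it too survives for all but finitely many $p$.

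Finally, $\mathrm{Inn}(\pi_g)$ is generated by point-pushes $T_aT_b^{-1}$ with $a,b$ nonseparating. These act as even permutations, since $T_a$ and $T_b$ are conjugate. For large $p$, the group $\beta_p(\mathrm{Inn}\,\pi_g)$ is therefore a nontrivial normal subgroup of $\mathrm{Alt}(m_p)$, and so equals it. ∎

**Corollary B.** The kernel of $\beta_p$ on $\pi_g=\mathrm{Inn}(\pi_g)$ is normal in $\mathrm{Aut}(\pi_g)$, hence characteristic. For $g\ge3$, perfectness makes the images of $\mathrm{Mod}_g$ and $\mathrm{Aut}^+(\pi_g)$ alternating. The 3-manifold groups in the statement are preimages in $\mathrm{Aut}^+(\pi_g)$ of infinite cyclic subgroups of $\mathrm{Mod}_g$. All the assertions now follow from Theorem A(2). ∎

## 4. Finding a trivial handle

A *piece* is a compact connected oriented surface of positive genus with one boundary component. A *handle* is a piece of genus one. Given a homomorphism $\rho$ from the fundamental group of a surface, an embedded handle is *trivial* if $\rho$ kills its fundamental group.

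For a finite group $G$, let $\tau(G)$ be the least $k$ such that every homomorphism from the fundamental group of a genus-$k$ piece to $G$ has a trivial handle.

**Theorem 4.1.** For each $n$, the function $\tau$ is bounded on the sections of $\mathrm{GL}_n(\mathbb F_p)$, uniformly in $p$.

### 4.1 Simple loops and band sums

Base a piece $S$ at an interval $I\subset\partial S$, with the boundary orientation. Let $L(S)\subset\pi_1S$ be the set of classes of properly embedded nonseparating arcs with endpoints in $I$ whose initial point precedes their terminal point. This set generates $\pi_1S$. Its members are freely homotopic to nonseparating curves.

Disjoint pieces $S_1,\dots,S_m$ in a connected surface can be joined to a disc by disjoint bands. This produces a piece $S=S_1\natural\cdots\natural S_m$, their *band sum*. Base each $S_i$ through its band, and number the bands in order along the disc. Joining consecutive arcs inside the disc shows that
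$$L(S_{i_1})\cdots L(S_{i_k})\subset L(S)\qquad(i_1<\dots<i_k,\ k\ge1).\tag{2}$$
The joined arc is nonseparating because its homology class is nonzero.

Given $\rho$, put $A(S)=\rho(L(S))\cup\{1\}$. Changing the basing only conjugates this set. By (2),
$$A(S_1)\cdots A(S_m)\subset A(S_1\natural\cdots\natural S_m).\tag{3}$$

**Lemma 4.2.** We have $\tau(G)\le|G|^2$. If $G$ is cyclic, then $\tau(G)\le2$. If $N\lhd G$, then $\tau(G)\le\tau(N)\,\tau(G/N)$.

*Proof.* In any sequence of $|G|$ elements of $G$, some nonempty consecutive product is trivial. By (2), every piece of genus $|G|$ therefore contains a nonseparating curve killed by $\rho$. In genus $|G|^2$ we obtain $|G|$ disjoint pieces $S_i$ containing such curves $b_i$. Choose $a_i\in L(S_i)$ crossing $b_i$ once. Some product $a_ia_{i+1}\cdots a_j$ is killed. It crosses $b_j$ once, and a neighbourhood of these two curves is a trivial handle.

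A homomorphism from a genus-two piece to a cyclic group factors through a primitive integral cohomology class. Mapping classes act through $\mathrm{Sp}_4(\mathbb Z)$, transitively on such classes. So the class vanishes on a handle.

For the last assertion, find $\tau(N)$ disjoint handles that are trivial in $G/N$. Their band sum maps into $N$, so it contains a trivial handle. ∎

### 4.2 Growth

For finite simple groups $Q$ of Lie type and rank at most $r$, there are $\varepsilon,\gamma\in(0,1)$, depending only on $r$, such that:

* every generating set $B$ satisfies $B^3=Q$ or $|B^3|\ge|B|^{1+\varepsilon}$ [PS, BGT];
* every nontrivial complex representation has degree at least $|Q|^\gamma$ [LS], so proper subgroups have order at most $|Q|^{1-\gamma}$;
* if $|A||B||C|>|Q|^{3-\gamma}$, then $ABC=Q$ [Go].

**Lemma 4.3.** There is $\eta=\eta(r)>0$ with the following property. Let $A,B,C\subset Q$ each contain $1$ and have size at least $s\ge1$. If $B$ generates $Q$ and $ABC\ne Q$, then $|ABC|\ge s^{1+\eta}$.

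*Proof.* Write $|ABC|=\kappa s$, so that $|AB|,|BC|\le\kappa s$. Ruzsa's inequality $|X||YZ|\le|YX^{-1}||XZ|$ gives
$$|B^{-1}BC|\le\frac{|AB||ABC|}{|A|}\le\kappa^2s,\qquad |B^{-1}BB^{-1}|\le\frac{|B^{-1}BC||BC|}{|C|}\le\kappa^3s.$$
Since $1\in B$, the second bound also gives $|B^2|\le\kappa^3s$. Two more applications give
$$|B^2B^{-1}|\le\frac{|B^2||B^{-1}BB^{-1}|}{|B|}\le\kappa^6s,\qquad |B^3|\le\frac{|B^2B^{-1}||B^2|}{|B|}\le\kappa^9s.$$
As $ABC\neq Q$, we have $s^3\le|Q|^{3-\gamma}$, and so $|Q|\ge s^{1+\gamma/3}$. Whether or not $B^3=Q$, it follows that $|B^3|\ge s^{1+\min(\varepsilon,\gamma/3)}$. Take $\eta=\min(\varepsilon,\gamma/3)/9$. ∎

**Proposition 4.4.** Let $Q$ be simple of Lie type and rank at most $r$. Suppose that $\tau(H)\le M$ for every proper subgroup $H<Q$. Then $\tau(Q)$ is bounded in terms of $r$ and $M$.

*Proof.* Let $p$ be the defining characteristic. A nontrivial composition factor of the adjoint module gives an irreducible embedding $Q\le\mathrm{GL}_d(\overline{\mathbb F}_p)$, with $d$ bounded in terms of $r$. Choose the least $j$ with
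$$(1+\eta)^j>4d^3(j+d^5),\tag{4}$$
and put $m=3^j$, $D=Md^2$ and $h=(2m+1)D$.

Suppose that $\Sigma$ is a piece of genus $h$ and that $\rho:\pi_1\Sigma\to Q$ has no trivial handle. Then every piece of genus at least $M$ in $\Sigma$ surjects onto $Q$. For a piece $S\subset\Sigma$, let $t(S)$ be the largest order of $\rho(c)$ over nonseparating curves $c\subset S$. Put $t=t(\Sigma)$.

**Step 1: no nonseparating curve is killed, and $A(S)\ne Q$ whenever $S$ has genus less than $h$.**

Suppose that a nonseparating curve $b$ is killed. Cut along $b$ and cap with two discs. The resulting surface has genus $h-1\ge M$, so it surjects onto $Q$. Every homotopy class of paths between the centres of the discs contains an embedded arc, obtained from a fixed arc by pushing one endpoint around a loop. Closing up these arcs gives curves that cross $b$ once and take every value in $Q$. The value $1$ yields a trivial handle, a contradiction.

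If $A(S)=Q$, choose a handle $S'$ disjoint from $S$ and an element $y\in L(S')$. Since $\rho(y)\ne1$, some $x\in L(S)$ has $\rho(xy)=1$. By (2), this kills a nonseparating curve.

**Step 2: if $S$ has genus $D$, then $A(S)$ spans the matrix algebra.**

Write $S$ as a band sum of $d^2$ pieces $S_i$ of genus $M$. Let $V_i$ be the span of $A(S_1)\cdots A(S_i)$, with $V_0$ the scalars. These spaces increase, so $V_i=V_{i+1}$ for some $i<d^2$. Then $V_i$ is stable under right multiplication by the generating set $A(S_{i+1})$, so it contains $Q$. By Burnside's theorem it is the full matrix algebra. Now use (3).

**Step 3: if $S$ has genus at most $h-D$, then**
$$t(S)\le|A(S)|\le t^{2d^3}.\tag{5}$$

For the lower bound, take an arc in $L(S)$ that crosses a curve of order $t(S)$ once. Twisting about that curve gives $t(S)$ distinct values.

For the upper bound, note that there are at most $s^2$ roots of unity of order at most $s$. Hence
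$$\text{matrices of order at most $s$ have at most $s^{2d}$ possible traces.}\tag{6}$$
Choose a genus-$D$ piece $S'$ disjoint from $S$, and a basis $y_1,\dots,y_{d^2}$ of the matrix algebra in $A(S')$. An element $x\in A(S)$ is determined by the $d^2$ traces $\mathrm{tr}(xy_\nu)$. By (3), each $xy_\nu$ has order at most $t$. So (6) gives the bound.

**Step 4: there are an integer $s\ge2$ and $m$ disjoint pieces $R_i$ of genus $2D$ such that**
$$|A(R_i)|\ge s,\qquad t\le m\,s^{2d^5}.\tag{7}$$

Choose a nonseparating curve $a$ whose image has order $t$. In its complement choose disjoint genus-$D$ pieces $S_i,S_i'$ for $1\le i\le m$. Join $S_i$ to $S_i'$ by disjoint bands, each crossing $a$ once. This is possible because $\Sigma\setminus a$ is connected of genus $h-1\ge2mD$. For $0\le k<t$, let $R_{i,k}$ be the image of the $i$th joined piece under $T_a^k$. For fixed $k$ these pieces are disjoint.

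The twist winds the band $k$ times around $a$. By (3),
$$A(R_{i,k})\supset A(S_i)\,z_i^kA(S_i')z_i^{-k},$$
where $z_i$ is conjugate to $\rho(a)^{\pm1}$ and $S_i'$ is based through the untwisted band.

Choose bases $(x_\mu)$ in $A(S_i)$ and $(y_\nu)$ in $A(S_i')$. The $d^4$ traces $\mathrm{tr}(x_\mu z_i^ky_\nu z_i^{-k})$ determine conjugation by $z_i^k$. Since $Q$ has trivial centre, they determine $k$. By (6), for each $i$ and each integer $s\ge1$, at most $s^{2d^5}$ values of $k$ satisfy $t(R_{i,k})\le s$.

Now take $s=\max_k\min_i t(R_{i,k})$. Step 1 gives $s\ge2$. Every $k$ satisfies $t(R_{i,k})\le s$ for some $i$, so $t\le ms^{2d^5}$. Set $R_i=R_{i,k}$ for a maximizing $k$. Then (5) gives $|A(R_i)|\ge s$.

**Step 5: contradiction.**

Join the $3^j$ pieces $R_i$ in threes, and repeat until one piece $R$ remains. Its genus is $2mD=h-D$. At each of the $j$ stages, the sets $A(\cdot)$ generate $Q$, and by Step 1 and (3) their triple products are proper. Lemma 4.3, (5) and (7) give
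$$s^{(1+\eta)^j}\le|A(R)|\le\big(3^js^{2d^5}\big)^{2d^3}\le s^{4d^3(j+d^5)},$$
where the last step uses $3\le s^2$. This contradicts (4). Hence $\tau(Q)\le h$. ∎

### 4.3 Proof of Theorem 4.1

By Larsen–Pink [LP, Theorem 0.2], a subgroup $G\le\mathrm{GL}_n(\mathbb F_p)$ has normal subgroups $G_3\le G_2\le G_1$ such that:

* $[G:G_1]\le J(n)$;
* $G_1/G_2$ is a product of simple groups of Lie type in characteristic $p$;
* $G_2/G_3$ is abelian of order prime to $p$;
* $G_3$ is a $p$-group.

Since $|G|<p^{n^2}$, the composition length of $G_3$, the number of Lie-type factors and their ranks are bounded in terms of $n$. By Schur–Zassenhaus, $G_2/G_3$ lifts to a subgroup. This subgroup is diagonalizable over $\overline{\mathbb F}_p$, so it has at most $n$ generators.

Thus every section of $\mathrm{GL}_n(\mathbb F_p)$ has a subnormal series of bounded length whose factors are cyclic, of order at most $J(n)$, or simple of Lie type in characteristic $p$ and rank at most $r=r(n)$.

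Put $\theta=1/(1-\gamma)>1$. We show by induction on $i$ that $\tau$ is bounded, uniformly in $p$, on sections of order less than $p^{\theta^i}$.

For $i=0$ there are no Lie-type factors in characteristic $p$, and Lemma 4.2 suffices. Now let $Q$ be a Lie-type factor of a section of order less than $p^{\theta^{i+1}}$. Its proper subgroups are sections of order at most $|Q|^{1-\gamma}<p^{\theta^i}$. By induction and Proposition 4.4, $\tau(Q)$ is bounded. Lemma 4.2 then bounds $\tau$ on the section.

Taking $\theta^i\ge n^2$ finishes the proof. ∎

## 5. Proof of Theorem C

Let $\Omega_g(G)$ be the set of $\mathrm{Mod}_g$-orbits on $\mathrm{Epi}(\pi_g,G)/\mathrm{Inn}(G)$. Adding a trivial handle defines the *stabilization* map $\Omega_g(G)\to\Omega_{g+1}(G)$. By Livingston [Li] (see also [DT, §6]), $\rho\mapsto\rho_*[\Sigma_g]$ identifies the direct limit with $H_2(G;\mathbb Z)$. Part 1 therefore follows from Theorem 4.1 and the next proposition.

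**Proposition 5.1.** Stabilization $\Omega_g(G)\to\Omega_{g+1}(G)$ is bijective for $g\ge2\tau(G)$.

*Proof.* Write $\tau=\tau(G)$. Every epimorphism on $\Sigma_{g+1}$ has a trivial handle. Replacing that handle by a disc gives a preimage, which we call its *collapse*. This proves surjectivity.

For injectivity, we must show that any two trivial handles $H,H'$ for the same epimorphism give equivalent collapses. If they are disjoint, both collapses are stabilizations of the result of collapsing both handles, so they are equivalent.

Consider the graph whose vertices are isotopy classes of genus-$\tau$ pieces in $\Sigma_{g+1}$, with edges given by disjointness. We show that it is connected, using Putman's trick [Pu]. The mapping class group is transitive on vertices. It is generated by the Lickorish twists, each supported in one standard handle or in two consecutive ones. Let $S$ be the piece containing the first $\tau$ handles. For each generator $T$, both $S$ and $T^{\pm1}S$ lie, up to isotopy, in the piece containing the first $\tau+1$ handles. As $g+1\ge2\tau+1$, they have a common neighbour. Induction on word length proves connectivity.

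Choose a path $S_0,\dots,S_k$ in this graph with $S_0$ disjoint from $H$ and $S_k$ disjoint from $H'$. Each $S_i$ contains a trivial handle $H_i$. Consecutive members of $H,H_0,\dots,H_k,H'$ are disjoint up to isotopy, so all their collapses are equivalent. ∎

For Part 2 we follow the argument of [DT, §7]. Let $G$ be nonabelian simple. The group $G^6$ is a section of $\mathrm{GL}_{6n}(\mathbb F_p)$. After increasing $g_0(n)$, we may assume that $g\ge3$ and that Part 1 applies to $G^6$.

Since $G$ is perfect, $H_2(G^6)=H_2(G)^6$. By Hall's lemma, six epimorphisms onto $G$ define an epimorphism onto $G^6$ exactly when they are distinct modulo $\mathrm{Aut}(G)$.

By Part 1, an orbit in $X(\Sigma_g,G)$ consists of the points having a representative with a given invariant $\xi\in H_2(G)$. Its ordered six-tuples of distinct points are therefore represented by the epimorphisms onto $G^6$ with invariant $(\xi,\dots,\xi)$. By Part 1 for $G^6$, these exist and form one orbit.

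The action is thus 6-transitive. By the classification of finite simple groups, its image is alternating or symmetric. Since $\mathrm{Mod}_g$ is perfect, the image is alternating. ∎
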